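\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\pa}{\partial}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\msh}{\mu\mathrm{sh}}

\title[Lagrangian double points and rational points]
{Double points of exact Lagrangian immersions and rational points of varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be a closed oriented manifold of even dimension $n$ with trivial complexified tangent bundle and Euler characteristic $\chi>0$. The least number of double points of an exact Lagrangian immersion $L\to\C^n$ is known to be $\frac12\chi$ or $\frac12\chi+2$. It is shown that this alternative encodes the existence of rational points: for every projective variety $X$ over $\Q$ there is a $9$-connected $40$-manifold for which the smaller value is attained exactly when $X(\Q)\ne\emptyset$. Consequently the least number of double points is not computable, even for simply connected manifolds. In contrast, if $n\ge 6$ and $L$ is stably parallelizable, the alternative is decided by $\pi_1$ and homology, up to connected sum with a homotopy sphere.
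\end{abstract}

\maketitle

\section{Introduction}\label{S:intr}

Let $L$ be a closed connected smooth $n$-manifold. An immersion $L\to\C^n=T^\ast\R^n$ is \emph{exact Lagrangian} if it pulls $p\,dq$ back to an exact form. A generic such immersion lifts to a Legendrian embedding in the $1$-jet space $J^1(\R^n)$, and its double points correspond to the Reeb chords of the lift, which generate Legendrian contact homology. By Gromov's h-principle, exact Lagrangian immersions exist precisely when $TL\otimes\C$ is trivial. In that case we write $s(L)$ for the least number of double points of a self-transverse one.

Arnold conjectured that $s(L)\ge\frac12\dim H_\ast(L)$. The inequality holds for immersions whose contact homology algebra has an augmentation \cite{EES2,EESa}, but it fails in general. Ekholm, Eliashberg, Murphy, and Smith \cite{EEMS} showed that $s(L)\le 2$ unless $n$ is even and $L$ is orientable. In the latter case they showed that $s(L)=\frac12|\chi(L)|$ if $\chi(L)<0$, and that
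\begin{equation}\label{e:EEMS}
s(L)\in\left\{\tfrac12\chi(L),\ \tfrac12\chi(L)+2\right\}\quad\text{if }\chi(L)>0.
\end{equation}
The alternative \eqref{e:EEMS} is where symplectic rigidity survives. Ekholm and Smith \cite{ES} resolved it for $\chi(L)=2$ and $n>4$: the smaller value occurs only for the standard sphere. We study it for arbitrary $\chi(L)>0$.

\begin{thm}\label{t:main}\hfill
\begin{itemize}
\item[{\rm (a)}] For every projective variety $X$ over $\Q$ there is a closed $9$-connected $40$-manifold $L_X$, with $TL_X\otimes\C$ trivial and $H_{\rm odd}(L_X;\Z)=0$, such that
$$
s(L_X)=\begin{cases}\frac12\chi(L_X)&\text{if }X(\Q)\ne\emptyset,\\
\frac12\chi(L_X)+2&\text{if }X(\Q)=\emptyset.\end{cases}
$$
There is an algorithm which produces $L_X$ from equations for $X$.
\item[{\rm (b)}] Let $L$ have dimension $2k\ge6$, with $TL\otimes\C$ trivial and $\chi(L)>0$. Assume that $TL$ is stably trivial over the $k$-skeleton. If $\pi_1(L)\neq1$ or $H_{\rm odd}(L;\Z)\ne0$, then $s(L)=\frac12\chi(L)+2$. Otherwise $s(L\#\Sigma)=\frac12\chi(L)$ for some homotopy sphere $\Sigma$, which can be taken standard if $L$ bounds a parallelizable manifold.
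\end{itemize}
\end{thm}

Hilbert's tenth problem over $\Q$ was recently given a negative solution \cite{OAI,BB}. In particular, by \cite[Corollary 1.2(5)]{BB}, no algorithm decides whether a smooth projective variety over $\Q$ has a rational point. This gives the following corollary, which is the only place where these two preprints are used.

\begin{cor}\label{c:undec}
No algorithm computes $s(L)$ for closed $9$-connected $40$-manifolds with $TL\otimes\C$ trivial and $H_{\rm odd}(L;\Z)=0$.
\end{cor}

The fundamental group plays no role here. Indeed, diffeomorphism is decidable for closed simply connected manifolds of dimension at least $5$ \cite{NW}. For the manifolds in Corollary \ref{c:undec} the number $\frac12\chi(L)$ is Arnold's bound, so the bound holds for all of them and it is undecidable whether it is attained.

Theorem \ref{t:main} (a) is proved in Subsection \ref{s:var}, and (b) in Subsection \ref{s:ring}. Part (b) is not a diffeomorphism classification. By \cite{ES} the sphere $\Sigma$ cannot always be omitted, and we do not determine all $\Sigma$ which work.

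Ekholm \cite{E} reduced the contact homology of a given Legendrian submanifold to a finite count of Morse flow trees. Corollary \ref{c:undec} shows that the inverse problem, of realizing a given manifold with the fewest generators, has no finite solution. For $n>2$ the flow tree theorem concerns fronts with only cusp edges. In $J^1(\R^n)$ this forces an orientable $L$ to be stably parallelizable, which the manifolds $L_X$ are not. We therefore do Morse theory on fronts by means of sheaves.

\subsection{Outline and two supporting theorems}\label{s:outline}
From now on $n$ is even and $L$ is oriented. We call a self-transverse exact Lagrangian immersion \emph{even} if it has exactly $\frac12\chi(L)$ double points. Theorem \ref{t:main} comes from matching a construction of even immersions with an obstruction to them.

Section \ref{S:defs} collects the facts about double points and sheaves that we use. Section \ref{S:handles} contains the construction.

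\begin{thm}\label{t:handles}
Let $n\ge4$, and assume that the rational Pontryagin classes of $L$ vanish. If $L$ bounds a compact connected manifold built from handles of even index only, then $L$ has an even immersion.
\end{thm}

The proof uses the Legendrian ambient surgery of Dimitroglou Rizell \cite{DR}, and is close in spirit to the construction of flexible Lagrangians in \cite{EGL}.

Section \ref{S:obstr} contains the obstruction. If $L$ is $9$-connected, then its stable tangent bundle defines a homomorphism $H_{10}(L)=\pi_{10}(L)\to\pi_{10}(BO)=\Z/2$, that is, a class $w(L)\in H^{10}(L;\Z/2)$.

\begin{thm}\label{t:obstr}
Let $L$ be a spin manifold with an even immersion. Then $\pi_1(L)=1$ and $H_{\rm odd}(L;\Z)=0$. Moreover, there is a graded subring $I\subset H^\ast(L;\Z)$ with the following properties.
\begin{itemize}
\item[{\rm (i)}] $I$ is a direct summand of half rank, and $I^n=0$.
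\item[{\rm (ii)}] If $L$ is $9$-connected, then $w(L)$ is the reduction of a class in $I^{10}$.
\end{itemize}
\end{thm}

The ring $I$ is the endomorphism ring of a sheaf. The statements on $\pi_1$ and homology, and (i), follow the pattern of \cite{EESa,ES,Li}. The new constraint is (ii). We prove it by lifting the sheaf up the Postnikov tower of the sphere spectrum until the $J$-homomorphism intervenes. Injectivity of $J$ was used to constrain Gauss maps of nearby Lagrangians by Abouzaid and Kragh \cite{AK} and by Jin \cite{Ji}. Obstruction theory over truncations of the sphere spectrum appears in the Floer theory of Porcelli and Smith \cite{PS}.

For $n=40$, (i) and (ii) produce an integral class $x$ with $x\equiv w(L)$ mod $2$ and $x^4=0$. In Section \ref{S:var} we realize a multiple of any quartic form as $x\mapsto x^4$, on a manifold for which this Diophantine condition is also sufficient. Encoding equations in cup products is a known route to undecidability in topology, see for example \cite{MW}. Section \ref{S:expl} gives examples.

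\section{Double points and sheaves}\label{S:defs}
In Subsection \ref{s:signs} we determine the signs of the double points of an even immersion. In Subsection \ref{s:sheaves} we recall results from microlocal sheaf theory and compute the contribution of a Reeb chord to morphisms of sheaves.

\subsection{Signs}\label{s:signs}
Let $\Lambda\subset J^1(\R^n)$ be the lift of a self-transverse exact Lagrangian immersion of $L$. A small perturbation does not change the number of double points. We may therefore assume that $\Lambda$ is embedded and real analytic, and that the projection $\Lambda\to\R^n$ is a local diffeomorphism at the upper and lower endpoints $c^\pm$ of each Reeb chord $c$. Near $c^\pm$, $\Lambda$ is then the $1$-jet of a function $f^\pm$. The chord is a nondegenerate critical point of $f^+-f^-$, with critical value its length $\ell(c)>0$. Let $\epsilon^\pm\in\{\pm1\}$ be the sign of the projection at $c^\pm$, and put
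$$
\sigma(c)=\epsilon^+\epsilon^-(-1)^{\ind(f^+-f^-)}.
$$
Push the immersion off itself by the differential of a small Morse function. Each critical point gives one intersection point. Each double point gives two, both of sign $\sigma(c)$ since $n$ is even. The total intersection number in $\C^n$ is zero, so
\begin{equation}\label{e:sign}
\chi(L)+2\sum_c\sigma(c)=0.
\end{equation}
Hence an immersion is even if and only if $\sigma(c)=-1$ for all $c$.

In terms of the contact homology grading, \eqref{e:sign} reads $\chi(L)=2\sum_c(-1)^{|c|}$, see \cite{EES1} and \cite[\S2]{ES}. So the even immersions are those whose Reeb chords all have even grading.

\begin{lma}\label{l:odd}
If a spin manifold $L$ has an even immersion, then $H_{\rm odd}(L;\Z)=0$.
\end{lma}

\begin{proof}
The contact homology differential is odd and all generators are even. It therefore vanishes, and there is an augmentation over every prime field $\mathbb F$. By the double point estimate of \cite{EES2,EESa}, the number of chords is at least $\frac12\dim H_\ast(L;\mathbb F)$. Thus $\chi(L)\ge\dim H_\ast(L;\mathbb F)$, and $H_{\rm odd}(L;\mathbb F)=0$ for all $\mathbb F$.
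\end{proof}

By Poincar\'e duality, $H_{\rm odd}(L;\Z)=0$ implies that $H_\ast(L;\Z)$ is torsion free.

\subsection{Sheaves}\label{s:sheaves}
Assume that $\Lambda$ is spin with vanishing Maslov class. Identify $J^1(\R^n)$ with the part of the cosphere bundle of $\R^n\times\R_z$ where the $dz$-component is positive. Microsupports are taken in the cosphere bundle. Write $T_s$ for translation by $s$ in $z$, and $\Lambda_s=T_s\Lambda$. Unless stated otherwise, sheaves take values in complexes of abelian groups, and $\Hom$ and $\otimes$ are derived. We use four known facts.

\smallskip
\noindent{\bf (S1)} \emph{Microlocalization} \cite{KS,Gu}. Microsheaves along $\Lambda$ form a locally constant sheaf of categories $\msh_\Lambda$, which under our assumptions is equivalent to that of local systems. We fix an equivalence. If $\Lambda$ is a component of the microsupport of $F$, we obtain a local system $\mu F$ on $\Lambda$, and $\mu F=0$ only if $\Lambda$ is absent from the microsupport. At a point $p$ where $\Lambda$ is the $1$-jet of $f$, the sheaf $F$ is microlocally isomorphic to $(\mu F)_p\otimes\Z_{\{z\ge f\}}[d(p)]$. Here $d$ is a Maslov potential, and $(-1)^{d(p)}$ is the sign of the projection at $p$, up to an overall sign.

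\smallskip
\noindent{\bf (S2)} \emph{Translation} \cite{Gu,KL,Li}. Let $F,G$ be compactly supported sheaves with microsupports in closed analytic Legendrians $\Lambda_F,\Lambda_G\subset J^1(\R^n)$. There are natural maps $\tau_a\colon G\to T_aG$ for $a\geq0$. For $s<s'$ the induced map $\Hom(F,T_sG)\to\Hom(F,T_{s'}G)$ is an isomorphism if $\Lambda_F\cap T_r\Lambda_G=\emptyset$ for all $r\in(s,s']$. For every $s$ and all small $\eta>0$ there is an exact triangle
$$
\Hom(F,T_{s-\eta}G)\to\Hom(F,T_sG)\to\Gamma\bigl(\Lambda_F\cap T_s\Lambda_G;\mu hom(F,T_sG)\bigr).
$$
Along a common component of the two microsupports, the second map is microlocalization.

\smallskip
\noindent{\bf (S3)} \emph{Doubling} \cite{Gu,KL}. Let $E$ be a local system on $\Lambda$, of any rank. For all small $\delta>0$ there is a compactly supported sheaf $D_\delta$ with microsupport in $\Lambda\cup\Lambda_\delta$, with microlocalization $E$ along $\Lambda$ and $E[-1]$ along $\Lambda_\delta$. On each member of a finite open cover independent of $\delta$, it is the fiber of $\tau_\delta\colon F_i\to T_\delta F_i$ for a locally defined sheaf $F_i$.

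\smallskip
\noindent{\bf (S4)} \emph{Spectra} \cite{Ji}. For sheaves of spectra, $\msh_\Lambda$ is a locally constant sheaf of categories with fiber the category of spectra. It is classified by
$$
\Lambda\xrightarrow{\ \gamma\ }U/O\xrightarrow{\ BJ\ }B\mathrm{Pic}(\mathbb S),
$$
where $\gamma$ is the stable Gauss map and $BJ$ is the delooped $J$-homomorphism. Microlocalization preserves colimits, and passing to $\Z$-modules recovers (S1).

\begin{lma}\label{l:degree}
Let $F$ and $G$ have microlocalizations $E$ and $E'$ along $\Lambda$. For each Reeb chord $c$ there is an integer $\kappa(c)$ such that the contribution of $c$ to the third term in {\rm (S2)} is
$$
\Hom(E_{c^+},E'_{c^-})[-\kappa(c)]\ \text{ at }s=\ell(c),\qquad
\Hom(E_{c^-},E'_{c^+})[\kappa(c)-n]\ \text{ at }s=-\ell(c).
$$
If the immersion is even, then every $\kappa(c)$ is odd.
\end{lma}

\begin{proof}
Suppose that $f_1-f_2$ has a nondegenerate critical point with value $0$ and index $i$. There, the stalk of $\mu hom(\Z_{\{z\ge f_1\}},\Z_{\{z\ge f_2\}})$ is the local cohomology of $\R^n$ with supports in $\{f_1\le f_2\}$. This is $\Z$ in degree $n-i$. Both formulas now follow from (S1), with
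$$
\kappa(c)=n-\ind(f^+-f^-)+d(c^+)-d(c^-).
$$
Finally, $(-1)^{\kappa(c)}=\sigma(c)$.
\end{proof}

\begin{lma}\label{l:torsion}
There is an integer $N$, independent of $\delta$, such that $\tau_{N\delta}\colon D_\delta\to T_{N\delta}D_\delta$ is zero for all small $\delta$.
\end{lma}

\begin{proof}
The map $\tau_{2\delta}$ vanishes on the fiber of any map $\tau_\delta$. It therefore vanishes on $D_\delta$ over each member of the cover in (S3), slightly shrunk. If two composable morphisms vanish over open sets $U$ and $V$ respectively, then their composite vanishes over $U\cup V$. So we may take $N$ to be twice the number of sets in the cover.
\end{proof}

\section{From handles to immersions}\label{S:handles}
In Subsection \ref{s:ambient} we prove Theorem \ref{t:handles}. In Subsection \ref{s:surgery} we find the required handlebodies for the manifolds in Theorem \ref{t:main} (b).

\subsection{One Reeb chord for each handle}\label{s:ambient}
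Let $Y$ be a finite complex whose cohomology is free and concentrated in even degrees. Then $K^{-1}(Y)=0$, and the Chern character is injective on $K^0(Y)$. Thus a complex bundle over $Y$ with vanishing rational Chern classes has a stable trivialization, unique up to homotopy.

\begin{proof}[Proof of Theorem \ref{t:handles}]
Let $W$ be the handlebody. The groups $H^j(W,L)\cong H_{n+1-j}(W)$ vanish for even $j$, so $H^\ast(W)\to H^\ast(L)$ is injective. Hence the rational Pontryagin classes of $W$ vanish, and $TW\otimes\C$ is stably trivial. Also $H_n(W)\cong H^1(W,L)=0$, because $L$ is connected. So $W$ has one $0$-handle, its other handles have index between $2$ and $n-2$, and the number of handles is $\chi(W)=\frac12\chi(L)$.

Let $W_i$ be the union of the first $i$ handles. We show by induction that $\pa W_i$ has a Legendrian embedding $\Lambda_i$ with exactly $i$ Reeb chords, all transverse. For $i=1$ take the lift of the Whitney sphere.

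Given $\Lambda_i$, the contact distribution $\xi\cong\C^n$ trivializes $T\Lambda_i\otimes\C$. The cohomology of $\pa W_i$ is free and even. By uniqueness, this trivialization agrees stably with the restriction of the trivialization of $TW\otimes\C$.

Let the next handle have index $j$. It is attached along a sphere $S\subset\Lambda_i$, which we take disjoint from the endpoints of chords, with an orthonormal normal frame $(v_0,\dots,v_{n-j})$. Ambient surgery \cite{DR} requires an isotropic $j$-disk $D$ with $\pa D=S$ and with interior disjoint from $\Lambda_i$. Its outward normal along $S$ should be $\sqrt{-1}\,v_0$, and the frame $(v_1,\dots,v_{n-j})$ should extend to a Lagrangian frame of its symplectic normal bundle.

A collar of $D$ is provided by the conormal direction dual to $v_0$ in a standard neighborhood $J^1(\Lambda_i)$. Along the collar, the data define a complex isomorphism $(TD\oplus\R^{n-j})\otimes\C\to\xi$. The obstruction to extending it over $D$ lies in $\pi_{j-1}U(n)=\pi_{j-1}U$. Rotate $\sqrt{-1}\,v_0$ to $v_0$, add a trivial line, and identify $D$ with the core of the handle. Up to a permutation of trivial complex lines, the isomorphism becomes the trivialization of $TW\otimes\C|_S$ induced by $\Lambda_i$. By the above, this extends stably over the core, so the obstruction vanishes.

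The relative h-principle for isotropic immersions \cite{EM} now gives an immersed disk $D$ with the required frame. Since $j<n$, after a generic perturbation its projection to $\C^n$ is embedded and meets the projection of $\Lambda_i$ only along $S$. Ambient surgery on such a disk yields a Legendrian embedding of $\pa W_{i+1}$, whose Reeb chords are those of $\Lambda_i$ together with one new transverse chord, of grading $n-j$ \cite[\S1.1.1]{DR}. This completes the induction.
\end{proof}

\subsection{Surgery on primitive classes}\label{s:surgery}
We use normal $B$-structures, for $B\to BO$, as in \cite{Kr}. Let $M$ be a $2k$-manifold with such a structure. By \cite[Lemma 2]{Kr}, any element in the kernel of $\pi_j(M)\to\pi_j(B)$, $1<j<k$, can be killed by a surgery whose trace carries an extension of the structure. The same holds for $j=k$ even, provided the element is represented by an embedded sphere with trivial normal bundle.

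\begin{lma}\label{l:primitive}
Let $M$ be closed and simply connected, of dimension $n=2k\ge6$, with $H_{\rm odd}(M)=0$. Let $M'$ be obtained by surgery on a sphere representing a primitive class $a\in H_j(M)$, $2\le j\le k$, and let $V$ be the trace. Then $M'$ is simply connected, $H_\ast(V)=H_\ast(M)/\Z a$, and $H_\ast(M')\to H_\ast(V)$ is injective with cokernel $\Z$ in degree $n-j$. In particular $H_{\rm odd}(M')=0$.
\end{lma}

\begin{proof}
We have $V\simeq M\cup e^{j+1}\simeq M'\cup e^{n-j}$. The map $H_{n-j}(V)\to H_{n-j}(V,M')=\Z$ is intersection with $a$. It is onto by Poincar\'e duality. The claims follow from the exact sequences of the two pairs and from van Kampen's theorem.
\end{proof}

\begin{prp}\label{p:parallel}
Let $L$ be as in Theorem \ref{t:main} {\rm (b)}, with $\pi_1(L)=1$ and $H_{\rm odd}(L)=0$. Then $L\#\Sigma$ has an even immersion for some homotopy sphere $\Sigma$. If $L$ bounds a parallelizable manifold, then $\Sigma$ can be taken standard.
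\end{prp}

\begin{proof}
Give $L$ a normal structure in the $k$-connected cover of $BO$. As long as the lowest nonzero reduced homology group has degree $j<k$, do surgery on a primitive class in it. By Lemma \ref{l:primitive} we reach a $(k-1)$-connected manifold without odd homology.

If its middle homology is nonzero, then $k$ is even. The signature vanishes because the rational Pontryagin classes of $L$ do, so there is a primitive class with self-intersection zero. It is represented by an embedded sphere. The normal bundle is stably trivial with Euler number zero, hence trivial. We may thus continue until we reach a homotopy sphere $\Sigma_0$.

Read backwards, the traces are obtained from $\Sigma_0\times[0,1]$ by attaching handles of even indices $n-j$. Remove a neighborhood of an arc which joins the two ends and misses the handles. The complement of an open disk in $\Sigma_0$ is a disk, so the result is a handlebody with only even handles. Its boundary is $L\#(-\Sigma_0)$, and Theorem \ref{t:handles} applies.

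If $L$ bounds a parallelizable manifold, use framed surgeries instead. Then $\Sigma_0$ bounds a parallelizable manifold of odd dimension, and is standard by \cite[Theorem 5.1]{KM}.
\end{proof}

\section{From immersions to subrings}\label{S:obstr}
In this section $L$ is spin and $\Lambda$ is the lift of an even immersion. By Lemma \ref{l:odd} the Maslov class vanishes, so Subsection \ref{s:sheaves} applies. In Subsection \ref{s:exist} we construct sheaves with microsupport in $\Lambda$. In Subsection \ref{s:ring} we compute their morphisms. In Subsection \ref{s:lift} we lift one of them to a truncation of the sphere spectrum and finish the proof of Theorem \ref{t:obstr}.

\subsection{Existence of sheaves}\label{s:exist}
For an embedded Lagrangian, Guillermou \cite{Gu} obtains a sheaf by moving the upper copy in (S3) far up. We show that even chords do not obstruct this.

\begin{prp}\label{p:exist}
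For every local system $E$ of free abelian groups on $\Lambda$ there is a compactly supported sheaf $F_E$ with microsupport in $\Lambda$ and $\mu F_E=E$.
\end{prp}

\begin{proof}
Call $t>0$ \emph{good} if it is not the length of a chord and there is a compactly supported sheaf $F$ with microsupport in $\Lambda\cup\Lambda_t$ and microlocalizations $E$ and $E[-1]$ there. Small $t$ are good by (S3). Let $N$ be as in Lemma \ref{l:torsion}. We only consider $\delta$ so small that this lemma applies and $(N+2)\delta$ is shorter than every chord.

We claim that if $t$ is good and no chord has length in $[t+\delta,\,t+(N+2)\delta]$, then $t+\delta$ is good.

Let $F$ be a sheaf for $t$, and let $G=T_tD_\delta$. The microsupport of $G$ lies in $\Lambda_t\cup\Lambda_{t+\delta}$. For small $\eta\in(0,\delta)$ consider
\begin{equation}\label{e:window}
\Hom(G,T_{-N\delta-\eta}F)\to\Hom(G,T_{-\eta}F).
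\end{equation}
By Lemma \ref{l:torsion} and the naturality of $\tau$, this map is zero on cohomology. For $s\in(-N\delta-\eta,0)$, our assumptions imply that the microsupports of $G$ and $T_sF$ can meet only in $\Lambda_t\cap\Lambda_s$. Both sheaves have microlocalization $E$ along these components. By (S2) and Lemma \ref{l:degree}, the cone of \eqref{e:window} has cohomology only in odd degrees. Hence $H^2\Hom(G,T_{-\eta}F)=0$.

The microsupports of $G$ and $F$ meet only in $\Lambda_t$. The triangle in (S2) therefore shows that
$$
H^1\Hom(G,F)\to H^1\bigl(\Lambda;\mathcal Hom(E,E[-1])\bigr)=\operatorname{End}(E)
$$
is onto. Choose $a\colon G\to F[1]$ which maps to the identity. The fiber of $a$ has no microsupport on $\Lambda_t$. Its microlocalizations along $\Lambda$ and $\Lambda_{t+\delta}$ are $E$ and $E[-1]$. This proves the claim.

Using many small steps, the claim carries goodness from $t$ to any $t'>t$ such that $[t,t']$ contains no chord length. One step from $\ell-\delta/2$ to $\ell+\delta/2$, with $\delta$ small, crosses a chord length $\ell$. So all large $t$ are good.

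For large $t$, a horizontal hyperplane separates the fronts of $\Lambda$ and $\Lambda_t$. Near this hyperplane $F$ is locally constant and compactly supported, hence zero. Let $F_E$ be the summand of $F$ below it.
\end{proof}

\subsection{The subring}\label{s:ring}
Let $F=F_\Z$, and let $E$ be a local system of free abelian groups. For small $\eta>0$ put
$$
H_+^\ast(E)=H^\ast\Hom(F,F_E),\qquad H_-^\ast(E)=H^\ast\Hom(F,T_{-\eta}F_E).
$$
For $|s|$ large the supports of $F$ and $T_sF_E$ are disjoint, so $\Hom(F,T_sF_E)=0$. Apply (S2) and Lemma \ref{l:degree} on $(-\infty,-\eta]$ and on $(0,\infty)$. Each chord $c$ contributes one stalk of $E$ to $H_-^{n-\kappa(c)}(E)$ and one to $H_+^{\kappa(c)+1}(E)$. Nothing cancels, since all $\kappa(c)$ are odd. Thus $H_-^\ast(E)$ is free and odd, and $H_+^\ast(E)$ is free and even. The triangle in (S2) at $s=0$ then gives $H^{\rm odd}(L;E)=0$ and exact sequences
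\begin{equation}\label{e:ses}
0\to H_+^{2j}(E)\to H^{2j}(L;E)\to H_-^{2j+1}(E)\to0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:obstr}, except for {\rm (ii)}]
Lemma \ref{l:odd} gives $H_{\rm odd}(L;\Z)=0$. Let $\pi=\pi_1(L)$, and let $E$ be the augmentation ideal of $\Z[\pi]$. Since $H^1(\pi;E)=H^1(L;E)=0$, the augmentation $\Z[\pi]\to\Z$ splits as a map of $\pi$-modules. An invariant element of $\Z[\pi]$ with augmentation $1$ exists only if $\pi$ is trivial.

Let $I=H_+^\ast(\Z)$. Microlocalization is a functor, so \eqref{e:ses} identifies $I$ with a subring of $H^\ast(L;\Z)$. The quotient is free, and the rank of $I$ is the number of chords, $\frac12\chi(L)$. Since $1\in I$, we have $H_-^1(\Z)=0$. So no chord has $\kappa(c)=n-1$, and $I^n=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main} {\rm (b)}]
The manifold $L$ is spin. If $\pi_1(L)\ne1$ or $H_{\rm odd}(L)\ne0$, then by the above it has no even immersion, and \eqref{e:EEMS} gives $s(L)=\frac12\chi(L)+2$. The remaining case is Proposition \ref{p:parallel}.
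\end{proof}

\subsection{Lifting towards the sphere spectrum}\label{s:lift}
Let $\pi_j$ be the $j$th stable stem, and let $R_j=\tau_{\le j}\mathbb S$, so that $R_0=\Z$. Let $\mathcal C$ be a presentable stable $\infty$-category with a conservative family of colimit preserving functors to spectra, which we call stalks. The following is standard obstruction theory.

\begin{lma}\label{l:lift}
Let $P$ be an $R_{j-1}$-module in $\mathcal C$ with stalks bounded below, and let $P_0=P\otimes_{R_{j-1}}\Z$. There is a class
$$
\theta(P)\in H^{j+2}\Hom_\Z(P_0,P_0\otimes\pi_j),
$$
natural for colimit preserving functors, with the following property. If $\theta(P)=0$, then $P\cong P'\otimes_{R_j}R_{j-1}$ for an $R_j$-module $P'$, which is an extension of $P$ by $\Sigma^jP_0\otimes\pi_j$.
\end{lma}

\begin{proof}
The map $R_j\to R_{j-1}$ is a square zero extension by $\Sigma^j\pi_j$ \cite[\S7.4.1]{Lu1}. So $R_j$ is the fiber product of two ring maps $R_{j-1}\to R_{j-1}\oplus\Sigma^{j+1}\pi_j$. The extension determines a bimodule map $R_{j-1}\to\Sigma^{j+2}\pi_j$, and $\theta(P)$ is its tensor product with $P$. A null-homotopy of $\theta(P)$ identifies the two base changes of $P$, see \cite{Ba}. Let $P'$ be the resulting fiber product. That $P'\otimes_{R_j}R_{j-1}\to P$ is an equivalence can be checked on stalks, where it is \cite[Theorem 16.2.0.2]{Lu2}. The last statement follows by tensoring $P'$ with $\Sigma^j\pi_j\to R_j\to R_{j-1}$.
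\end{proof}

\begin{proof}[Proof of Theorem \ref{t:obstr} {\rm (ii)}]
Apply Lemma \ref{l:lift} to sheaves of spectra on $\R^{n+1}$, starting from $F=F_\Z$. Since $I$ is free and $\pi_j$ is finite for $j\ge1$, the obstruction to passing from $R_{j-1}$ to $R_j$ lies in $I^{j+2}\otimes\pi_j$. As $L$ is $9$-connected, this group vanishes for $1\le j\le7$. So $F$ lifts to a sheaf $P$ of $R_7$-modules. This sheaf is an iterated extension of shifts of the sheaves $F\otimes\pi_j$, so its microsupport lies in $\Lambda$. The next obstruction is a class
$$
\theta(P)\in I^{10}\otimes\pi_8.
$$

Let $a\colon S^{10}\to\Lambda$ represent a homology class on which all of $I^{10}$ vanishes. Let $\mathcal C_a$ be the category of global sections of $a^\ast\msh_\Lambda$, with coefficients in spectra. Microlocalization followed by pullback preserves colimits, and takes $P$ to an $R_7$-module $Q$ in $\mathcal C_a$. Its reduction $Q_0$ is the constant local system $\Z$. By naturality,
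$$
\theta(Q)=a^\ast\theta(P)=0\quad\text{in }H^{10}(S^{10};\pi_8).
$$
So $Q$ lifts to an $R_8$-module $Q'$. The stalks of $Q'$ are bounded below and reduce to $\Z$, hence are free of rank one over $R_8$. A section with invertible values trivializes a bundle of module categories. Thus, by (S4), the composite
$$
S^{10}\xrightarrow{\ \gamma\circ a\ }U/O\xrightarrow{\ BJ\ }B\mathrm{Pic}(\mathbb S)\to B\mathrm{Pic}(R_8)
$$
is null-homotopic. On $\pi_{10}$, the last two maps induce the classical $J$-homomorphism $\pi_8(O)=\Z/2\to\pi_8$, which is injective \cite{Ad}. So $\gamma\circ a$ is null-homotopic. Stably, $TL$ is the pullback under $\gamma$ of the tautological bundle, and therefore $w(L)(a)=0$.

We have shown that $w(L)$ vanishes on the annihilator $A\subset H_{10}(L)$ of $I^{10}$. The group $H_{10}(L)/A$ is free, and its dual is $I^{10}$ because $I^{10}$ is a direct summand. Hence $w(L)$ is the reduction of an element of $I^{10}$.
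\end{proof}

\section{From varieties to manifolds}\label{S:var}
In Subsection \ref{s:quartic} we associate manifolds to a quartic form and a parity vector. In Subsection \ref{s:zeros} we determine when they have even immersions. In Subsection \ref{s:var} we deduce Theorem \ref{t:main} (a).

\subsection{Manifolds with a prescribed quartic form}\label{s:quartic}
Let $B=\Omega S^{11}$. It has one cell in each dimension divisible by $10$. Its homology ring is $\Z[t]$ and its rational cohomology ring is $\Q[u]$, where $t$ and $u$ are dual generators of degree $10$. Let $\nu\colon B\to BO$ be obtained by looping the nontrivial element of $\pi_{11}(B(BO))=\Z/2$. This element is torsion, so the rational Pontryagin classes of $\nu$ vanish.

For $x\in\Z^m$, define $p_x\colon B^m\to B$ by looping a self-map of $S^{11}$ of degree $x_i$ in the $i$th factor and then multiplying the loops. On homology, $p_x$ is the ring map $t_i\mapsto x_it$, and $p_x^\ast u=\sum x_iu_i$. Since $\nu$ is a loop map, $\nu\circ p_x$ is the sum over $i$ of the maps obtained by looping $x_i\in\Z/2$. Its homotopy class therefore depends only on the reduction $w\in(\Z/2)^m$ of $x$. We denote it by $\nu_w$.

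Let $\Omega^w$ and $\Omega$ be the bordism groups of closed $40$-manifolds with normal structures in $(B^m,\nu_w)$ and $(B,\nu)$, respectively. By the Pontryagin--Thom construction and Serre's theorem they are finitely generated, and the fundamental class identifies them rationally with $H_{40}(B^m;\Q)$ and $H_{40}(B;\Q)$. This has two consequences.
\begin{itemize}
\item The homomorphism $\Omega\to\Z$, $[V]\mapsto\langle u^4,[V]\rangle$, has finite kernel. Let $e$ be the order of the kernel. It is an absolute constant.
\item For every quartic form $f\in\Z[x_1,\dots,x_m]$ there are $[V]\in\Omega^w$ and an integer $C>0$ such that
\begin{equation}\label{e:quartic}
\Bigl\langle\bigl(\textstyle\sum x_iu_i\bigr)^4,[V]\Bigr\rangle=Cf(x)\quad\text{for all }x\in\Z^m.
\end{equation}
\end{itemize}

We say that $L$ has \emph{type} $(f,w)$ if it has a normal structure in $(B^m,\nu_w)$ such that
\begin{itemize}
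\item[(1)] $[L]=e[V]$ for some $V$ as in \eqref{e:quartic},
\item[(2)] the map $L\to B^m$ is a $20$-equivalence, and
\item[(3)] the Betti number $b_{20}(L)$ is at least $4$.
\end{itemize}
Such manifolds exist. Start from $e$ copies of $V$, achieve (2) by surgery below the middle dimension \cite[Corollary 1]{Kr}, and achieve (3) by connected sum with copies of $S^{20}\times S^{20}$.

Let $L$ have type $(f,w)$. By (2) and Poincar\'e duality, $L$ is $9$-connected, and its homology is free and concentrated in degrees divisible by $10$. Its rational Pontryagin classes vanish. Hence $TL\otimes\C$ is stably trivial, by Subsection \ref{s:ambient}, and so trivial for dimension reasons. The signature is zero, so $b_{20}(L)$ is even. Identifying $H^{10}(L;\Z)$ with $\Z^m$, we have
\begin{equation}\label{e:data}
\langle x^4,[L]\rangle=eCf(x),\qquad w(L)=w.
\end{equation}

\subsection{Zeros and even immersions}\label{s:zeros}
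We use the following theorem of Kreck \cite[Theorem D]{Kr}. Let $q>2$ be even, and let $M_0,M_1$ be closed simply connected $2q$-manifolds with the same Euler characteristic and the same normal $(q-1)$-type. Assume that they admit bordant normal $(q-1)$-smoothings, and that $M_0$ has a connected summand $S^q\times S^q$. Then $M_0$ and $M_1$ are diffeomorphic.

\begin{prp}\label{p:zeros}
Let $L$ have type $(f,w)$, with $w\ne0$. Then $L$ has an even immersion if and only if there is $x\in\Z^m$ with $f(x)=0$ and $x\equiv w$ mod $2$.
\end{prp}

\begin{proof}
Suppose that $L$ has an even immersion. Theorem \ref{t:obstr} gives $x\in I^{10}$ with $x\equiv w(L)$, and $x^4\in I^{40}=0$. By \eqref{e:data}, $f(x)=0$.

Conversely, let $x$ be such a zero. Since $w\ne0$, the greatest common divisor of its coordinates is odd. Dividing by it, we may assume that $x$ is primitive. Composition with $p_x$, together with a homotopy $\nu\circ p_x\simeq\nu_w$, defines a homomorphism $\Omega^w\to\Omega$. By \eqref{e:quartic}, it takes $[V]$ into the finite kernel of order $e$. So it takes $[L]=e[V]$ to zero.

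Perform surgeries, compatible with the normal structure in $B$, on $m-1$ spheres which form a basis of the kernel of $x\colon H_{10}(L)\to\Z$. Let $L'$ be the result. It is null-bordant in $\Omega$. By Lemma \ref{l:primitive}, the map $L'\to B$ is an isomorphism on homology below degree $20$, and $H_{20}(L')\cong H_{20}(L)$ compatibly with the maps to $H_{20}(B)$. The group $H_{20}(L)$ maps onto $H_{20}(B^m)$. The latter maps onto $H_{20}(B)$, because the products $x_ix_j$ have no common factor. Hence $L'\to B$ is a $20$-equivalence. Also $\chi(L')=4+b_{20}(L)$.

We compare $L'$ with the boundary of a handlebody. Start with the $31$-disk bundle over $S^{10}$ whose stable normal bundle is $\nu|_{S^{10}}$. Represent the attaching map of the $20$-cell of $B$ by an embedded $19$-sphere in its boundary. Attach a $20$-handle along this sphere, compatibly with the normal structure, as in Subsection \ref{s:surgery}. This gives a $41$-manifold with a normal structure in $B$, which maps by a homotopy equivalence to the $20$-skeleton. Let $W'$ be its boundary connected sum with $g$ copies of $S^{20}\times D^{21}$, where
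$$
g=\tfrac12\bigl(b_{20}(L)-2\bigr)\ge1.
$$
Up to homotopy, $W'$ is obtained from $\pa W'$ by attaching cells of dimension at least $21$. So $\pa W'\to B$ is a $20$-equivalence. Moreover $\pa W'$ is null-bordant in $\Omega$, and $\chi(\pa W')=2(3+g)=\chi(L')$.

Compose the maps to $B$ with the appropriate Moore--Postnikov stage of $\nu$. We see that $L'$ and $\pa W'$ have the same normal $19$-type and bordant normal $19$-smoothings. By Kreck's theorem, $L'\cong\pa W'$. Reversing the $m-1$ surgeries attaches handles of index $30$ to $W'$. Thus $L$ bounds a manifold with handles of indices $0$, $10$, $20$, and $30$ only, and Theorem \ref{t:handles} gives an even immersion.
\end{proof}

\subsection{Varieties}\label{s:var}

\begin{proof}[Proof of Theorem \ref{t:main} {\rm (a)}]
After a Veronese embedding, $X\subset\mathbb P^r$ is cut out by quadratic forms $Q_1,\dots,Q_l\in\Z[y_0,\dots,y_r]$. Introduce eight more variables $v_1,\dots,v_8$, and put
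$$
f(y,v)=\sum_iQ_i(y)^2+\Bigl(\sum_iy_i^2-\sum_jv_j^2\Bigr)^2.
$$
Let $w$ be the parity vector with all $y_i$ even and all $v_j$ odd.

A zero of $f$ with parity $w$ has $v\ne0$, hence $y\neq0$, and so gives a point of $X(\Q)$. Conversely, represent a point of $X(\Q)$ by an integer vector $y$ divisible by $4$. Then $\sum y_i^2=8(M+1)$ with $M\ge0$. By Gauss's theorem, $M$ is a sum of three, and hence of eight, triangular numbers $\frac12a_j(a_j+1)$ with $a_j\ge0$. Setting $v_j=2a_j+1$ gives a zero of $f$ with parity $w$.

Let $L_X$ be any manifold of type $(f,w)$. The formula for $s(L_X)$ follows from Proposition \ref{p:zeros} and \eqref{e:EEMS}.

It remains to find such a manifold algorithmically. We describe manifolds as compact semialgebraic $C^1$ submanifolds of Euclidean space, defined with integer coefficients. This determines the diffeomorphism type. Fix once and for all the integer $e$, a triangulated model of a high skeleton of $B$, and a semialgebraic map from it to a Grassmannian which represents $\nu$. Products and Whitney sums then give finite models for $(B^m,\nu_w)$ in the relevant range of dimensions.

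A \emph{certificate} consists of manifolds $V$ and $L$, a bordism from $e$ copies of $V$ to $L$, the maps and homotopies which make up their normal structures, and a null-homotopy of the $1$-skeleton of a triangulation of $L$, all semialgebraic with integer coefficients. The Tarski--Seidenberg algorithm checks whether given data are of this kind. Semialgebraic sets can be triangulated effectively. Equation \eqref{e:quartic} and conditions (2) and (3) are then checked by computing homology and cup products, since $L$ is certified to be simply connected.

A certificate which passes these checks exists. Indeed, manifolds of type $(f,w)$ exist, compact smooth manifolds and maps between compact polyhedra have semialgebraic models, and Tarski's transfer principle makes the parameters in these models algebraic. So we enumerate all candidates and output $L$ from the first one that passes.
\end{proof}

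\section{Examples}\label{S:expl}
We illustrate the two parts of Theorem \ref{t:main}.

Let $G$ be a compact semisimple Lie group with maximal torus $T$, and assume $\dim G/T\ge6$. The flag manifold $G/T$ is simply connected and has no odd homology. Let $H$ be the centralizer of a generic point on a wall of the Weyl chamber. Then $G/T$ bounds the disk bundle $G\times_HD^3$. Up to a Euclidean factor, this bundle is a tubular neighborhood of an adjoint orbit in the Lie algebra, so it is parallelizable. By Theorem \ref{t:main} (b), $s(G/T)$ is half the order of the Weyl group.

The manifolds of type $(f,w)$ are also simply connected without odd homology, and their Pontryagin classes vanish. Proposition \ref{p:zeros} gives the following values.
$$
\begin{array}{c|c|c}
f&w&s(L)-\frac12\chi(L)\\\hline
x_1^4&(1)&2\\
(x_1^2-9x_2^2)^2&(1,1)&0\\
(x_1^2-9x_2^2)^2&(1,0)&2\\
(x_1^2-17x_2^2)^2&(1,1)&2
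\end{array}
$$
The second and third rows differ only in the parity condition. In the last row, $f$ has a $2$-adic zero of the required parity, and the two extra double points are forced by the irrationality of $\sqrt{17}$. Likewise, Selmer's curve $3a^3+4b^3+5c^3=0$ has points over $\R$ and over every $\Q_p$, but none over $\Q$. Its manifold $L_X$ therefore needs the two extra double points.

\begin{rmk}
In contrast with Theorem \ref{t:main} (b), these extra double points cannot be removed by changing the smooth structure. The stable spherical fibration of $TL$ is a homotopy invariant, and $J$ is injective on $\pi_9(O)$ \cite{Ad}. So $w(L)$ is a homotopy invariant. By Theorem \ref{t:obstr}, if $X(\Q)=\emptyset$, then no closed manifold homotopy equivalent to $L_X$ has an even immersion.
\end{rmk}

\begin{thebibliography}{EEMS}
\bibitem[AK]{AK} M. Abouzaid, T. Kragh, \emph{On the immersion classes of nearby Lagrangians}, J. Topol. 9 (2016).
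\bibitem[Ad]{Ad} J. F. Adams, \emph{On the groups $J(X)$, IV}, Topology 5 (1966).
\bibitem[Ba]{Ba} S. Barkan, \emph{Explicit square zero obstruction theory}, arXiv:2211.07034.
\bibitem[BB]{BB} M. Bhargava, A. Burungale, \emph{A Diophantine definition of $\Z$ in $\Q$}, arXiv:2611.16130.
\bibitem[DR]{DR} G. Dimitroglou Rizell, \emph{Legendrian ambient surgery and Legendrian contact homology}, J. Symplectic Geom. 14 (2016).
\bibitem[E]{E} T. Ekholm, \emph{Morse flow trees and Legendrian contact homology in $1$-jet spaces}, Geom. Topol. 11 (2007).
\bibitem[EEMS]{EEMS} T. Ekholm, Y. Eliashberg, E. Murphy, I. Smith, \emph{Constructing exact Lagrangian immersions with few double points}, Geom. Funct. Anal. 23 (2013).
\bibitem[EESa]{EESa} T. Ekholm, J. Etnyre, J. Sabloff, \emph{A duality exact sequence for Legendrian contact homology}, Duke Math. J. 150 (2009).
\bibitem[EES1]{EES1} T. Ekholm, J. Etnyre, M. Sullivan, \emph{Non-isotopic Legendrian submanifolds in $\R^{2n+1}$}, J. Differential Geom. 71 (2005).
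\bibitem[EES2]{EES2} T. Ekholm, J. Etnyre, M. Sullivan, \emph{Orientations in Legendrian contact homology and exact Lagrangian immersions}, Internat. J. Math. 16 (2005).
\bibitem[ES]{ES} T. Ekholm, I. Smith, \emph{Exact Lagrangian immersions with a single double point}, J. Amer. Math. Soc. 29 (2016).
\bibitem[EGL]{EGL} Y. Eliashberg, S. Ganatra, O. Lazarev, \emph{Flexible Lagrangians}, Int. Math. Res. Not. (2020).
\bibitem[EM]{EM} Y. Eliashberg, N. Mishachev, \emph{Introduction to the h-principle}, Amer. Math. Soc., 2002.
\bibitem[Gu]{Gu} S. Guillermou, \emph{Sheaves and symplectic geometry of cotangent bundles}, Ast\'erisque 440 (2023).
\bibitem[Ji]{Ji} X. Jin, \emph{Microlocal sheaf categories and the $J$-homomorphism}, arXiv:2004.14270.
\bibitem[KS]{KS} M. Kashiwara, P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.
\bibitem[KM]{KM} M. Kervaire, J. Milnor, \emph{Groups of homotopy spheres: I}, Ann. of Math. 77 (1963).
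\bibitem[Kr]{Kr} M. Kreck, \emph{Surgery and duality}, Ann. of Math. 149 (1999).
\bibitem[KL]{KL} C. Kuo, W. Li, \emph{Spherical adjunction and Serre functor from microlocalization}, arXiv:2210.06643.
\bibitem[Li]{Li} W. Li, \emph{Estimating Reeb chords using microlocal sheaf theory}, arXiv:2106.04079.
\bibitem[Lu1]{Lu1} J. Lurie, \emph{Higher algebra}, 2017.
\bibitem[Lu2]{Lu2} J. Lurie, \emph{Spectral algebraic geometry}, 2018.
\bibitem[MW]{MW} F. Manin, S. Weinberger, \emph{Algorithmic aspects of immersibility and embeddability}, arXiv:1812.09413.
\bibitem[NW]{NW} A. Nabutovsky, S. Weinberger, \emph{Algorithmic aspects of homeomorphism problems}, Contemp. Math. 231 (1999).
\bibitem[OAI]{OAI} OpenAI, \emph{Hilbert's tenth problem over the rational numbers}, preprint, 2026.
\bibitem[PS]{PS} N. Porcelli, I. Smith, \emph{Bordism of flow modules and exact Lagrangians}, arXiv:2401.11766.
\end{thebibliography}

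\end{document}
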